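\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\Tr{\mathrm{Tr}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{The Boltzmann Equation for the Many-Body Hamiltonian Evolution of a Dilute Repulsive Quantum Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ quantum particles in $\R^3$ with a factorized initial density matrix. They interact through a smooth repulsive potential of finite range and arbitrary strength. We prove that in the low-density limit the gas obeys the nonlinear, spatially inhomogeneous Boltzmann equation with the exact quantum cross section, for a fixed fraction of the mean free time. This is a quantum counterpart of Lanford's theorem. The dynamics is the unmodified Schr\"odinger evolution, and nothing is assumed about it at positive times. Repulsion enters through the many-body Morawetz inequality, in the form given by Grillakis and Margetis.
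\end{abstract}

\section{Introduction}

Mean-field equations describe a quantum gas as long as few of its particles have been scattered. Over a mean free time a positive fraction of them collide, and the state is far from a tensor product. The one-particle distribution of a dilute gas is nevertheless expected to obey a closed law, namely Boltzmann's equation with the cross section of two-body quantum scattering~\cite{Sp}. In this paper we derive that law.

The Hamiltonian is
\begin{equation}
H_N=\tfrac12\sum_a p_a^2+\sum_{a<b}V(x_a-x_b),\qquad p_a=-i\nabla_a,\quad x_a\in\R^3 .
\end{equation}
The only assumption on the interaction is
\begin{equation}\label{rep}
V\in C_c^\infty(\R^3)\ \text{is radial},\qquad V'(r)\le0 .
\end{equation}
In the low-density limit $V$ is fixed and the density is of order $\eps\to0$. The mean free path, the mean free time and the size of the cloud are of order $L:=1/\eps$. Thus we take $N=\lfloor L^2\rfloor$.

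To specify the data, let $g(x,v)=\int\hat g(\xi,v)e^{i\xi x}d\xi$ be a Schwartz function, compactly supported in $v$, such that $f_0:=|g|^2$ has integral one. Set
\begin{equation}\label{data}
\gamma=(2\pi)^3\eps\,g_\eps g_\eps^*,\qquad g_\eps=\int\hat g(\xi,p)e^{i\eps\xi x}d\xi .
\end{equation}
Then $\gamma\ge0$, $\Tr\gamma=L^2$, and the rescaled Wigner function of $\gamma/L^2$ tends to $f_0$. The state of the gas is
\[
\Gamma_N(t)=e^{-itH_N}(\gamma/L^2)^{\otimes N}e^{itH_N}.
\]
As in~\cite{BCEP}, the particles obey Maxwell--Boltzmann statistics.

Let $\psi_q$ be the outgoing scattering solution of $h=-\Delta+V$ with incident wave $e_q=e^{iqx}$, and let ${\sf t}(q',q)=\la e_{q'},V\psi_q\ra$. The Boltzmann equation reads
\begin{equation}\label{Boltz}
\partial_tf+v\cdot\nabla_xf=\int_{\R^3}dv_*\int_{S^2}d\omega\;|v-v_*|\,
\Big|\frac{{\sf t}(|q|\omega,q)}{4\pi}\Big|^2\,(f'f_*'-ff_*),
\end{equation}
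where $q=(v-v_*)/2$ and $v',v_*'=(v+v_*)/2\pm|q|\omega$. The total collision rate is bounded. Hence the Picard series with datum $f_0$ converges in $L^1_v(C_b(\R^3_x))$ for a short time.

\step{Main result.} {\it Assume~\eqref{rep} and~\eqref{data}. There is $t_0>0$, depending only on $V$ and $g$, such that for $0\le t\le t_0$ and all $\xi,\eta\in\R^3$,
\begin{equation}\label{main}
\lim_{\eps\to0}\Tr\bigg\{\Gamma_N(t/\eps)\,\Big|\frac1N\sum_ae^{i(\eps\xi x_a+\eta p_a)}-\int e^{i(\xi x+\eta v)}f(t,x,v)\,dx\,dv\Big|^2\bigg\}=0 .
\end{equation}
Consequently, for every $j$ the rescaled Wigner function of the $j$-particle marginal of $\Gamma_N(t/\eps)$ converges to $f(t)^{\otimes j}$ as a tempered distribution.}
\medskip

The second assertion follows from the first by multiplying $j$ of the averages in~\eqref{main}, each of which has norm at most one.

For classical particles the short-time theorem is due to Lanford~\cite{Lan}. It has recently been extended to long times~\cite{DHM,DJW}. The closest quantum result known to us is that of Benedetto, Castella, Esposito and Pulvirenti~\cite{BCEP}. For small $V$, they showed that a subseries of the BBGKY expansion converges to the solution of~\eqref{Boltz}. They left open the control of the full expansion; see also their review~\cite{BCEPr}. For one particle among random obstacles, the linear Boltzmann equation was derived by Erd\H os and Yau~\cite{EY} and, at low density, by Eng and Erd\H os~\cite{EE}. In the weak-coupling limit there are derivations that are conditional on properties of the solution~\cite{ESY,CH}, and a theorem on equilibrium time correlations of lattice fermions in dimension at least four~\cite{MNST}. Related results for classical waves are~\cite{LS,DH}.

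Our starting point is the work of Grillakis and Margetis~\cite{GM}, who asked what repulsion implies for the many-body evolution. They showed that the total contribution of the forces to the Morawetz identity with weight $\sum|x_a-x_b|$ has a sign. Positive commutators of this kind go back to Lavine~\cite{Lav}. Here this sign takes the place of a smallness assumption on $V$.

Two further difficulties are unrelated to the size of $V$. First, the number of interference terms grows faster than exponentially, so that any loss of a logarithm per collision would shrink $t_0$ to zero. We bound each term by a determinant, and exploit the fact that this determinant is a monic quadratic in suitable collision times. Second, the remainder of a truncated expansion involves the unknown $N$-body state. We avoid it by constructing an approximation in norm to that state. The approximation is the exponential of a sum of clusters, in the spirit of Wu's pair excitation ansatz~\cite{Wu}, multiplied by a cutoff. The cutoff comes from the heat-flow transport of Kim and Milman~\cite{KM}, which we use as a formal series in the manner of Nicolai~\cite{Nic}. The combination of truncation with unitarity is taken from~\cite{EY}, and the use of time layers is suggested by~\cite{DHM}.

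Section~\ref{s2} derives a few-body estimate from the Morawetz inequality. Section~\ref{s3} uses it to write few-body propagators in terms of two-body vertices. Section~\ref{s4} estimates the resulting diagrams. Section~\ref{s5} approximates the $N$-body state, and Section~\ref{s6} identifies the limit. Throughout, $L$ is large, $\la s\ra=(1+|s|^2)^{1/2}$, and $O(L^{-\infty})$ means smaller than every power of $1/L$. For a pair $e=\{a,b\}$ we write $x_e=x_a-x_b$, $q_e=(p_a-p_b)/2$ and $V_e=V(x_e)$. We also write $H_0=\frac12\sum p_a^2$ and $X(t)=e^{itH_0}Xe^{-itH_0}$.

\section{First Estimate by a Morawetz Commutator}\label{s2}

This section concerns a fixed number $\nu$ of particles, and constants may depend on $\nu$. Let $V_\lambda=\sum\lambda_eV_e$ with $\lambda_e\in[0,1]$, and let $H_\lambda=H_0+V_\lambda$. Choose a radial $W\in C_c^\infty$ equal to one on the support of $V$. For $\eta\ge0$, let $\mathcal G^\eta$ and $\mathcal T^\eta$ be the convolutions in time with
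\[
-i1_{t>0}\,e^{-\eta t-itH_0}\qquad\text{and}\qquad V_\lambda\delta(t)-i1_{t>0}\,V_\lambda e^{-\eta t-itH_\lambda}V_\lambda .
\]
An {\it $R$-gap}, $R\ge1$, is an operator $\mathcal D=\mathcal G^{\eta'}-\mathcal G^{\eta''}$ with $0\le\eta'\le\eta''\le1/R$. It is free propagation with a weight at most $\min(1,t/R)$. We prove that
\begin{equation}\label{res}
\sup_{z\notin\R}\|W_e(H_\lambda-z)^{-1}W_{e'}\|\le C,
\end{equation}
and that a product with $m$ $R$-gaps, not necessarily equal, satisfies
\begin{equation}\label{resc}
\|\mathcal T^\eta\mathcal D\mathcal T^\eta\cdots\mathcal D\mathcal T^\eta\|_{L^2_tL^2\to L^2_tL^2}\le C^{m+1}R^{-c(m-\nu)} .
\end{equation}
The argument has four steps: (i) the free case of~\eqref{res}; (ii) bounded energies; (iii) large energies; (iv) analytic continuation in the coupling. In the first three we remove the center of mass.

\step{(i)} We follow~\cite{IO}. If $e\cap e'\neq\emptyset$, freeze all variables except $x_e$. The $L^1\to L^\infty$ estimate gives
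\begin{equation}\label{io}
\|W_{e'}e^{-itq_e^2}W_e\|\le C\la t\ra^{-3/2}.
\end{equation}
If $e\cap e'=\emptyset$, then $W_e(s)$ and $W_{e'}(t)$ commute. Apply Kato's estimate $\int\|W_e(t)\psi\|^2dt\le C\|\psi\|^2$, first in dual form in $s$ and then in $t$. The retarded operator is then bounded by the product of the two smoothing constants. This proves~\eqref{res} for $\lambda=0$, also with rapidly decaying weights in place of $W$.

If $W_e$ is accompanied by a smooth cutoff to $|q_e|\ge\rho$, the free bound tends to zero as $\rho\to\infty$. Indeed, the smoothing constant is then $O(\rho^{-1/2})$, which settles disjoint pairs. For intersecting pairs, cut the time axis into intervals of length $\delta$. By~\eqref{io}, the diagonal blocks and the blocks at distance greater than $1/\delta$ contribute $O(\delta^{1/2})$. The other blocks contribute $O(\delta^{-2}\rho^{-1/2})$.

\step{(ii)} Let $D=\sum_e\la x_e\ra$ and $A=\frac12(\nabla D\cdot p+p\cdot\nabla D)$. The gradient of a convex function is monotone, so $(x_a-x_b)\cdot(\nabla_aD-\nabla_bD)\ge0$. This is the triangle argument of~\cite{GM}. With~\eqref{rep} it gives $-\nabla D\cdot\nabla V_\lambda\ge0$, and hence
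\[
i[H_\lambda,A]=p\cdot D''p-\tfrac14\Delta^2D-\nabla D\cdot\nabla V_\lambda\ \ge\ 15\sum_e\la x_e\ra^{-7}.
\]
Let $|z|\le z_0$, $(H_\lambda-z)u=W_{e'}F$ and $U^2=\sum_e\|\la x_e\ra^{-7/2}u\|^2$. Then
\[
U^2\le|\la Au,W_{e'}F\ra|+|\mathrm{Im}\,z|\,|\la u,Au\ra| .
\]
By local elliptic regularity the first term is at most $C(U+\|F\|)\|F\|$. For the second we use $|\mathrm{Im}\,z|\|u\|^2\le CU\|F\|$ and $\|\nabla u\|^2\le2z_0\|u\|^2+CU\|F\|$. It follows that $U\le C(z_0)\|F\|$.

\step{(iii)} We use induction on $\nu$. Let $\mathcal W=(W_e)_e$, $\mathcal V=\mathrm{diag}(\lambda_eV_e)$ and $\mathcal K=\mathcal W(H_0-z)^{-1}\mathcal W^*$. Since $\mathcal W(H_\lambda-z)^{-1}\mathcal W^*=(1+\mathcal{KV})^{-1}\mathcal K$, it suffices to bound $1+\mathcal{KV}$ from below.

Take a partition of unity $\phi_0+\sum_\sigma\phi_\sigma=1$ in the relative momenta, at scale $\rho$. Here $\phi_0$ is supported in $|p|\le C\rho$, and $\sigma$ runs over the splittings of the particles into two groups. On the support of $\phi_\sigma$ we have $|q_e|\ge\rho$ for each pair $e$ that joins the groups. The commutators $[\phi,\mathcal{KV}]$ are $O(1/\rho)$ by (i). For $|z|\ge C'\rho^2$ we have $\mathcal{KV}\phi_0=O(1/\rho)$.

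Let $\mathcal V_\sigma$ retain only the pairs within the groups. By (i), $\mathcal K(\mathcal V-\mathcal V_\sigma)\phi_\sigma\to0$ as $\rho\to\infty$. The operator $1+\mathcal{KV}_\sigma$ is block triangular. Its inverse is bounded once~\eqref{res} is known for the decoupled groups and for pairs within them. For two pairs in the same group this is the inductive hypothesis. For pairs in different groups it follows from the commutation argument in (i). Therefore $\|F\|\le C\|(1+\mathcal{KV})F\|+o(1)\|F\|$. Fixing $\rho$ large and using (ii) for the remaining $z$ proves~\eqref{res}.

\step{(iv)} Write $\mathcal T^\eta=\mathcal W^*{\bf t}\mathcal W$, where ${\bf t}=\mathcal V(1-\mathcal W\mathcal G^\eta\mathcal W^*\mathcal V)^{-1}$. Replace $\mathcal V$ by $s\mathcal V$. By~\eqref{res}, $\bf t$ is bounded for $s\in[0,1]$. It is therefore bounded and analytic in a fixed complex neighborhood of $[0,1]$. The same holds for the product $Y(s)=(\mathcal W\mathcal D\mathcal W^*{\bf t})^\nu$.

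For small $|s|$, expand $Y$ in its Born series. Among the $\nu$ pairs that act just before the $\nu$ gaps, two must intersect. So some pair $e$ is followed immediately by a gap, and later by a first pair $e'$ that meets $e$. The part of the term between $e$ and $e'$ has time kernel $W_{e'}e^{-itq_e^2}W_e\,Z(t)$, where $Z(t)$ does not act on $x_e$. Suppose this part contains $j$ intermediate potentials. Then (i) gives $\|Z(t)\|\le(C|s|)^j\min(1,t/R)$, because the gap lasts at most $t$. By~\eqref{io}, $\|Y(s)\|\le CR^{-1/2}$ for small $|s|$. The two-constants theorem yields $\|Y(1)\|\le CR^{-c}$, and~\eqref{resc} follows.

\step{Remark 2.1.} Apart from the term $V_\lambda\delta(t)$ when $m=0$, the kernel of the product in~\eqref{resc} is bounded at each fixed time by $C^{m+1}R^{-c(m-\nu-2)}$. To see this, expose one free propagator at each end by means of $\mathcal T^\eta=V_\lambda+V_\lambda\mathcal G^\eta\mathcal T^\eta$ and its mirror image, and apply Kato's estimate to these two propagators.

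\section{Representation of the Few-Body Evolution by Vertices}\label{s3}

The Born series diverges for large $V$. In this section we construct a substitute for it.

A {\it vertex} is a two-body operator $X$ which sends the plane wave $|p_a,p_b\ra$ to $\int a(p_a,p_b,k)\,|p_a+k,p_b-k\ra\,dk$. Its norm is
\[
\|X\|_*=\sum_{k^0\in\mathbb Z^3}\ \sup_{p_a^0,p_b^0}\|a\|_{A(p_a^0,p_b^0,k^0)} .
\]
Here $\|\cdot\|_{A(y)}$ is the Wiener norm on a large fixed cube centered at $y$: the least mass of a measure whose Fourier transform equals $a$ there. Note that $\|X(s)\|_*\le C\|X\|_*$ for $|s|\le1$. In a product $X_m(t_m)\cdots X_1(t_1)$, a vertex is {\it closing} if its two particles are already connected by earlier vertices.

Fix $\delta>0$. We define a {\it gate} on a set $B$ of particles in the layer $[s,s']$.
\begin{itemize}
\item If $|B|=2$, it is an operator $\int_s^{s'}X_t(t)\,dt$ with $\|X_t\|_*\le C(V)$.
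\item If $|B|\ge3$, it is a sum of a bounded number of integrals $\int dt\int d\mu_t\,X_m(t_m)\cdots X_1(t_1)$ with $m$ bounded. In each integral the pairs are fixed and connect $B$. Moreover $\|X_i\|_*\le1$, $t_i\in[s,s'+1]$, $t_j\ge t_i-1$ for $j>i$, and
\begin{equation}\label{weight}
|\mu_t|\le L^\delta\prod_{i\ \rm closing}\la t_i-t_{i-1}\ra^{1/20}.
\end{equation}
\end{itemize}
We prove the following for every $\nu_0$ and $\delta$. There is a positive power $P$ of $L$, and there are gates $\tilde u_B(t)$ in $[s,t]$ for $2\le|B|\le\nu_0$ and $t-s\le L^{1/2}$. They vanish at $t=s$ and are covariant under relabeling. On states with $H_0\le P^2$ they change $H_0$ by at most $CP^{3/2}$, and they satisfy
\begin{equation}\label{gateeq}
i\partial_t\tilde u_B=\sum_{e\subset B}V_e(t)\tilde u_B+\sum_{\{B',B''\}}\ \sum_{a\in B',\,b\in B''}V_{ab}(t)\,\tilde u_{B'}\tilde u_{B''}+r_B .
\end{equation}
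The second sum runs over the splittings of $B$, and $\tilde u=1$ for a single particle. The error $r_B$ is $O(L^{-\infty})$ times a gate in $[t,t+1]$.

We proceed as follows. (i) Two particles are treated directly. (ii) Operators with smooth kernels are expanded in vertices. (iii) The gates are defined. (iv) The loss incurred in (ii) is removed by a choice of scale. The last step plays the role that Wiener's lemma plays in~\cite{BG}.

\step{(i)} Let $X_\sigma=Ve^{-i\sigma h}e^{-i\sigma\Delta}$. We claim that $\sup_{\sigma\ge0}\|X_\sigma\|_*<\infty$. For $\sigma\le1$ this follows from the Dyson series. For larger $\sigma$ set
\[
J(k,q,\zeta)=\la Ve_{q+k},(h-(\zeta+i0)^2)^{-1}Ve_q\ra .
\]
The localized free resolvent has kernel $e^{i\zeta|x-y|}/4\pi|x-y|$, so its $\zeta$-derivatives are bounded. By~\eqref{res}, and by commutation with $\nabla$, all derivatives of $J$ are bounded and decay rapidly in $k$, uniformly in $q$ and $\zeta\in\R$. Stone's formula gives
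\[
\mu_s:=\la Ve_{q+k},e^{-ish}Ve_q\ra=\frac1{\pi i}\int_\R e^{-is\zeta^2}J\,\zeta\,d\zeta .
\]
Stationary phase yields $|\partial_s^j\mu_s|\le Cs^{-3/2-j}$ for $s\ge1$, with the same uniformity for all derivatives in $(k,q)$. The symbol of $X_\sigma$ is
\begin{equation}\label{symb}
(2\pi)^{-3}\big[{\sf t}(q+k,q)+ie^{i\sigma q^2}b_\sigma\big],\qquad b_\sigma=\int_0^\infty e^{isq^2}\mu_{\sigma+s}\,ds .
\end{equation}
The first term is a smooth function of $(k,q,|q|)$, so it has finite norm.

On a shell $|q|\sim r\ge\sigma^{-1/2}$, integration by parts gives $b_\sigma=O(\sigma^{-3/2}r^{-2})$, and each $q$-derivative costs $\max(1,1/r)$. The Wiener norm of $e^{i\sigma q^2}$ is $O(\sigma^{3/2}r^3)$ on such a shell if $r\le1$, and it is $O(\sigma^{3/2})$ on a unit cube. A shell with $r\le1$ thus contributes $O(r)$, and a cube away from the origin contributes $O(1)$. For $r\le\sigma^{-1/2}$, subtract the smooth function $\int_\sigma^\infty\mu_s\,ds$ from $b_\sigma$. The difference is $O(r)$, with the same cost for derivatives. Summing over dyadic $r$ proves the claim. We have also shown that $b_\sigma=O(\sigma^{-1/2}\la k\ra^{-m})$ for every $m$.

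\step{(ii)} Let $\sigma$ now denote a partition of the $\nu$ particles, and let $\rho$ be a positive power of $L$. We call $X$ {\it regular of type $\sigma$ at scale $\rho$} if it acts trivially on the singletons and has momentum kernel $a(p',p)\prod_{B\in\sigma}\delta\big(\sum_{j\in B}(p_j'-p_j)\big)$ in the other variables, where
\[
|\partial^\alpha a|\le C_{\alpha,m}L^{b}\rho^{|\alpha|}\big(1+(|p|+|p'|)/\rho\big)^{-m}
\]
for some fixed $b$ and all $\alpha,m$. Such an $X$ is a superposition of products of vertices along a spanning forest of $\sigma$, with total weight at most
\begin{equation}\label{conv}
\rho^{C(\nu)}\|X\|+O(L^{-\infty}).
\end{equation}
Indeed, up to $O(L^{-\infty})$ the function $a$ equals its convolution with a kernel of width $\rho^{-2}$ whose Fourier transform is one near the origin. Hence finitely many derivatives of $a$ are bounded by $\rho^C\|X\|+O(L^{-\infty})$. Now localize to unit cubes and expand in Fourier series. Each term is a product of one-particle multipliers and delta functions, and this is a product of vertices along the forest. The cubes with $|p|+|p'|>\rho^2$ contribute $O(L^{-\infty})$.

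Regular operators arise as follows. Let $U_\lambda(t,s)=e^{itH_0}e^{-i(t-s)H_\lambda}e^{-isH_0}$. Let $X_\lambda$ be a product of a fixed number of factors $U_\lambda(t,s)$ and $V_\lambda(s)$, with times in $[0,R]$. For a partition $\pi$, let $X_\pi$ correspond to $\lambda_e=1$ inside the blocks and $\lambda_e=0$ otherwise. Define $X^\sigma$ by $X_\pi=\sum_{\sigma\le\pi}X^\sigma$. Then
\begin{equation}\label{reg}
X^\sigma,\ \text{smoothly cut off to incoming }|p|\le\rho,\ \text{is regular at scale }(R\rho)^{C(\nu)} .
\end{equation}
To prove this we use the forest formula~\cite{AR}. It writes $X^\sigma$ as a sum, over the forests $\mathcal F$ with components $\sigma$, of averages of $\prod_{e\in\mathcal F}\partial_{\lambda_e}X_\lambda$ over values $\lambda$ that vanish between the blocks. Each derivative inserts a factor $V_e(s)$. Each commutator with $x$ or $p$ costs at most $CR^2$. A factor $x_e$ with $e\in\mathcal F$ can be commuted through to $V_e(s)$, where $x_e=x_e(s)-2sq_e$ costs $CR\la p\ra$. So each relative position within a block, and each commutator with $x$, costs $(R\la p\ra)^C$, while each commutator with $p$ costs $R^C$. Sobolev's inequality gives~\eqref{reg}. The number of factors affects $b$ and $C_{\alpha,m}$, but not $C(\nu)$.

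\step{(iii)} Let $u_B$ be the fully connected part of $U(t,s)$ on $B$. It satisfies~\eqref{gateeq} with $r_B=0$. For $|B|=2$ we have $u_B=-i\int_s^tX_{t'-s}(t')\,dt'$. We define $\tilde u_B$ by cutting the symbol off smoothly at $|k|\le P^{1/2}$. By (i), this is a gate.

For $|B|\ge3$, let $(\beta_i)$ be a smooth partition of unity of $[0,2P^2]$ on intervals of length $P^{3/2}$. Let $\alpha_i$ be a similar cutoff, equal to one within distance $P^{3/2}$ of the support of $\beta_i$. Set
\[
\tilde u_B=\sum_i\alpha_i(H_0)\,u_B\,\beta_i(H_0).
\]
On $H_0\le4P^2$, both $V_e$ and $U_\lambda$ change $H_0$ by at most $P^{4/3}$, up to $O(L^{-\infty})$. For $V_e$ this follows from the decay of $\hat V$. For $U_\lambda$, insert $\phi(H_\lambda)=\int\hat\phi(s)e^{isH_\lambda}ds$, where $\phi$ is a cutoff that varies on the scale $P^{4/3}/10$. Only $|s|\le1/P$ matters. So the Dyson series can be stopped at a fixed order, and $\hat V$ can be restricted to $|k|\le P^{1/4}$. Each correction to $\phi(H_0)$ then contains a divided difference of $\phi$ at nearby energies, and vanishes away from the transition region of $\phi$. Since $\phi(H_\lambda)$ is conserved, the assertion follows.

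Thus, for all $|B|\ge2$, the error $r_B$ has norm $O(L^{-\infty})$ after a smooth cutoff that equals one on $H_0\le P^2$. It is regular at a scale $L^C$, so~\eqref{conv} expresses it by vertices at time $t$. Here and below, we give each vertex its own time variable by writing $X(t)=\int_0^1[X(-s)](t+s)\,ds$. This proves the statement about $r_B$.

\step{(iv)} It remains to prove~\eqref{weight} for $\nu=|B|\ge3$. We have
\[
U(t,s)=1-i\iint_{s<t_1\le t_2<t}e^{it_2H_0}\mathcal T^0(t_2-t_1)e^{-it_1H_0}dt_1dt_2 .
\]
Let $R_j=P^{\Lambda^j}$ and $\eta_j=1/R_j$ for $0\le j\le J$, and let $\eta_{J+1}=0$. The constants $\Lambda$ and $J$ are chosen below. Set $\mathcal D_j=\mathcal G^{\eta_{j+1}}-\mathcal G^{\eta_j}$, $\mathcal D=\sum_j\mathcal D_j$ and $\mathcal T=\mathcal T^{\eta_0}$. The resolvent identity gives
\[
\mathcal T^0=\sum_{m<\bar m}\mathcal T(\mathcal D\mathcal T)^m+(\mathcal T\mathcal D)^{\bar m}\mathcal T^0 .
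\]
By~\eqref{resc}, a large fixed $\bar m$ makes the last term smaller than any prescribed power of $1/L$. Its contribution to $\tilde u_B$ is regular at a scale $L^{C(\nu)}$. By~\eqref{conv} it has the required form, with weight at most one. The $O(L^{-\infty})$ errors below are disposed of in the same way.

Take one term of the sum and prescribe the types $j$ of its gaps. For a level $i\in\{0,\dots,J\}$, cut the term at all gaps of type at least $i$, and call the pieces {\it bursts}. A burst of duration $\tau$ is damped by $e^{-\tau/R_i}$, so we may assume $\tau\le R_i^2$. Momenta start below $CP$ and change by at most $R_i^C$ in each burst. Hence we may insert cutoffs to $|p|\le R_i^C$ between the bursts. Decompose each burst into its parts $X^\sigma$. The connected part of $U$ consists of the products whose partitions together connect $B$.

Apply~\eqref{reg} and~\eqref{conv} to each burst, and place its vertices within one unit of its starting time. Including the integral over its duration, a burst costs $R_i^C$ times its norm, which is bounded in Remark~2.1. The multipliers $\alpha_i,\beta_i$ cost $P^C$. A cut gap of type $j$ has weight at most $(\la\Delta t\ra/R_j)^{1/20}$, where $\Delta t$ is the difference of the starting times of the adjacent bursts. We use this bound when the next burst begins with a closing vertex. For the other gaps, of which there are fewer than $\nu$, we use the bound one.

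Discard the $\nu$ gaps of highest type. Let $x_j$ be $\log R_j$ times the number of remaining gaps of type $j$. Apart from the product in~\eqref{weight}, the logarithm of the weight is at most
\begin{equation}\label{pig}
C\log R_J+C_1x_i-\frac1{40}\sum_{j>i}x_j-c_1x_0\,1_{i\ge1},
\end{equation}
if we take $\Lambda=40C_1$. Here $C,C_1,c_1$ depend only on $\nu_0$ and $V$.

Suppose that $40C_1x_i\le\sum_{j>i}x_j$ for some $i<J$. Then we choose this level. Otherwise the tails $\sum_{j\ge i}x_j$ decrease geometrically with ratio $\vartheta=40C_1/(1+40C_1)$, so that $x_J\le\vartheta^Jx_0/(1-\vartheta)$. For a large fixed $J$ this gives $C_1x_J\le c_1x_0$, and we choose $i=J$. In both cases~\eqref{pig} is at most $C\Lambda^J\log P$. Taking $P$ to be a sufficiently small power of $L$ proves~\eqref{weight}.

\section{Second Estimate by Determinants}\label{s4}

Let $t\le T:=t_0L$. Divide $[0,t]$ into layers of length $L^{1/2}$, of which the last may be shorter, and add the {\it extra layer} $[t,t+1]$. A {\it side} is a time-ordered product of gates on subsets of $\{1,\dots,n\}$ of size at most $\nu_0$, with disjoint subsets within each layer. A {\it diagram} consists of two sides, the ket $\mathcal A$ and the bra $\mathcal B$. Its {\it value} is $\Tr(\mathcal B^*O\mathcal A\gamma^{\otimes n})$, where $O$ is a product of at most two one-particle Weyl operators. In sums over diagrams, we sum over the subsets and their layers.

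The {\it order} of a side is $\sum(|B|-1)$, summed over its gates. Let $\mathcal F$ be its forest of non-closing vertices. The {\it excess} of the side is
\[
\sum(|B|-2)+\ell_0,\qquad \ell_0:=\sum(|B|-1)-|\mathcal F| .
\]
The order and the excess $y$ of a diagram are the sums over its two sides. The order is at most $2(n-1)+y$. A {\it tree diagram} has $y=0$, and the distinct pairs on which its gates act form a tree. Set $y^*=0$ for tree diagrams and $y^*=\max(y,1)$ otherwise.

Our aim is to show that there are $c,C,\delta>0$, independent of $\nu_0$ and $t_0\le1$, such that for large $L$
\begin{equation}\label{diag}
\frac1{n!}\sum L^{cy^*}\,|\text{value}|\ \le\ CL^2(Ct_0)^{n-1}.
\end{equation}
The sum runs over the connected $n$-particle diagrams of order at most $\delta^2\log^2L$.

There are five steps. (i) The integrand at fixed times is bounded by a determinant. (ii) The determinant is bounded from below. (iii) The times are integrated. (iv) Powers of $L$ are gained from the excess and from cycles. (v) The diagrams are counted.

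Expand the gates, and let $E$ be the number of vertices. The number $\ell$ of closing vertices is at most $C(\nu_0)y$, and $E\le2n+\ell\le C(\nu_0)\log^2L$. Let $\mathcal F,\mathcal F'$ be the ket and bra forests. Let $G$ be the simple graph on the particles formed by $\mathcal F\cup\mathcal F'$. Each edge of $G$ is colored ket, bra or both. The {\it core} of a graph is what remains after leaves are removed repeatedly. A {\it branch point} has degree at least three in the core. Let $m$ be the number of branch points of $G$. Adding or deleting an edge changes this number by at most two.

\step{(i)} In the trace, each particle runs through a closed loop. The vertices cut the loops into $2E$ {\it lines}. A line $l$ has the signed duration $\tau_l=t_{\rm end}-t_{\rm start}$. A {\it flow} is a real function on the lines that is conserved at every vertex. On the Euclidean space of flows consider
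\begin{equation}\label{form}
Q(z,z)=\sum_l\tau_lz_l^2=-2\sum_vt_vk_vw_v .
\end{equation}
Here $k_v$ is the transfer at the vertex $v$, and $w_v=z_a-z_b+k_v$ in terms of the incoming values $z_a,z_b$. Let $\Delta=\prod\max(1,|\lambda_i|)$, where the $\lambda_i$ are the eigenvalues of $Q$. We claim that the trace $I$ at fixed times obeys
\begin{equation}\label{fixed}
|I|\le C^E\eps^{n-3}\,\Delta^{-3/2}\prod_v\|X_v\|_* .
\end{equation}

By~\eqref{data}, $\gamma=(2\pi)^3\eps\int F_\eps(\xi,p)e^{i\eps\xi x}d\xi$. The functions $F_\eps$ are uniformly Schwartz, and they confine the momenta on both sides of $\gamma$ to a fixed ball. The trace fixes the sum of the $n$ shifts $\eps\xi_j$. This produces the factor $\eps^{n-3}$.

Fix the $\xi_j$ and localize each line momentum to a unit cube. Starting from $\gamma$ on both sides, the sum over the cubes of the product of the local Wiener norms is at most $C^E\prod\|X_v\|_*$. Use as coordinates the momenta of the lines outside a spanning tree. The singular values of the matrix of $Q$ in these coordinates dominate the $|\lambda_i|$. Expanding $\det(1+iQ)$, we find a principal minor, possibly the empty one, of size at least $2^{-2E}\Delta$. In the corresponding variables we use
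\[
\Big|\int e^{-iQ/2}a\Big|\le C^E|\det Q|^{-3/2}\|a\|_A .
\]
The other variables range over unit cubes. This proves~\eqref{fixed}.

\step{(ii)} For any two families of $r$ flows,
\begin{equation}\label{minor}
|\det Q(u_i,u_j')|\le\Delta\,\mathrm{vol}(u)\,\mathrm{vol}(u').
\end{equation}
Suppose a subspace is cut out by $O(E)$ integer equations of bounded norm, and carries integer coordinate functionals. By Hadamard's inequality its dual basis has volume at most $C^E$. Also, adding a bounded form to $Q$ changes $\Delta$ by at most a factor $C^E$.

{\it Loops within one side.} Consider the flows supported on lines that join consecutive ket vertices. Their dimension is the number of closing ket vertices. Add $2$ to the durations of the lines that carry them, so that these durations are at least one. By Kirchhoff's theorem, the determinant of $Q$ on these flows is
\[
\kappa=\sum_{\text{spanning forests}}\ \prod_{l\notin\text{forest}}(\tau_l+2).
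\]
Omitting one incoming line $v^-\to v$ at each closing vertex $v$ leaves a spanning forest. Hence $\kappa\ge C^{-E}\prod_v\la t_v-t_{v^-}\ra$. Define $\kappa'$ for the bra in the same way, with the opposite sign. Then
\begin{equation}\label{low1}
\Delta\ge C^{-E}\kappa\kappa' .
\end{equation}

{\it Loops through both sides.} Extend $\mathcal F$ to a spanning tree $\mathcal S$ of the particles by vertices of $\mathcal F'$. Call the other vertices of $\mathcal F'$ {\it crossing}. We show that
\begin{equation}\label{low2}
\Delta\ge C^{-E}\kappa\prod_{v\ \rm crossing}\la\phi_v(t_v)\ra,
\end{equation}
where each $\phi_v$ is a monic quadratic polynomial.

We use an elementary observation. Let $d_I$ be indexed by subsets $I$ of an ordered set, and let it be independent of the $t_v$ with $v$ later than all of $I$. Suppose that for all such $I$,
\[
d_{I\cup v}=\pm t_v^r\,d_I+\text{lower powers of }t_v,
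\]
with a sign independent of $I$. Project the vector $(d_{I\cup v})_I$ on the vector $(d_I)_I$. It follows that including $v$ multiplies the $\ell^2$ norm of the family by at least $\la\phi(t_v)\ra$. Here $\phi$ is monic of degree $r$, with coefficients independent of $t_v$ and of the later variables.

A particle is {\it pinned} if it lies on a cycle of the multigraph of ket vertices. The crossing vertices form a forest on the particles. Root each of its trees, at a pinned particle if there is one. A crossing vertex is {\it special} if some pinned particle lies on its child side, and {\it ordinary} otherwise. The following are coordinates on the flows:
\begin{itemize}
\item $k_v$ for each $v\notin\mathcal S$;
\item the initial momentum of the child, for each ordinary $v$;
\item $w_v$ for each special $v$;
\item the initial momenta of the roots.
\end{itemize}
For a set $I$ of crossing vertices, let $d_I$ be the principal minor of $Q$ in the $k_v$ of the closing ket vertices and the two coordinates of each $v\in I$. The ket durations are shifted as above, so $d_\emptyset=\kappa$. The minor $d_I$ does not contain the times of the closing bra vertices, nor those of the crossing vertices outside $I$.

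Let $I$ consist of ordinary vertices. The basis vector of a child $j$ is the flow ${\bf 1}_j$ that is constant around the loop of $j$, and
\begin{equation}\label{row}
Q({\bf 1}_j,z)=\sum_{v\ni j}\pm t_vk_v(z).
\end{equation}
These vectors are $Q$-orthogonal to themselves, to each other and, as $j$ is not pinned, to the ket flows. Therefore $d_I=\pm\kappa(\det M_I)^2$, where $M_I$ pairs them with the basis vectors of the $k_v$, $v\in I$. The time $t_v$ enters only column $v$, in the rows of its child and its parent. Order the ordinary vertices from the leaves toward the roots. The observation then applies to $\det M_I$ with $r=1$. This gives the ordinary factors in~\eqref{low2}, with $\phi_v$ the square of a linear polynomial. By~\eqref{row}, $\phi_v$ depends only on the times in $\mathcal S$ and the earlier ordinary times. In particular it does not depend on the order of the vertices along the loops.

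Now add the special vertices one at a time. By~\eqref{form}, $t_v$ occurs only in the entries $(k_v,w_v)$ and $(w_v,k_v)$. Hence $d_{I\cup v}=-t_v^2d_I+\cdots$. The observation with $r=2$, together with~\eqref{minor}, proves~\eqref{low2}.

The special polynomials do depend on the order along the loops, so we must count the positions of the special vertices. Let $s_j$ of them act on particle $j$. Add the closing vertices to $G$ as edges. The special edges lie on paths between pinned particles, and so they belong to the core. Those parallel to an edge of a ket cycle form a subgraph with $\sum(\deg-2)_+\le2\ell$. The others form a forest whose leaves are branch points, and there are at most $m+2\ell$ branch points. Thus $\sum_j(s_j-4)_+\le m+4\ell$. If $E_j$ vertices act on particle $j$, the number of positions is at most
\begin{equation}\label{pos}
\prod_jE_j^{s_j}\le C^EE^{m+4\ell}.
\end{equation}

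\step{(iii)} Fix the subsets of the gates, their sequences of pairs, the two forests and the vertices $v^-$. Fix also the positions along the loops of the closing vertices and of all vertices in gates with $|B|\ge3$. Given the colored graph $G$, there are at most $E^{C(\nu_0)y}$ choices. The other vertices follow each other in the order of their times. The times determine the layers up to $3^E$ choices.

Fix further the positions of the special vertices, at the cost~\eqref{pos}. For any monic quadratic, $\int_\R\la\phi(s)\ra^{-3/5}ds\le C$. We can therefore integrate
\begin{equation}\label{maj}
(\kappa\kappa')^{-11/10}\prod_v\la\phi_v(t_v)\ra^{-3/5}
\end{equation}
over the closing bra times, the special times, the ordinary times and the closing ket times, in this succession and in reverse order within each group. Each integral gives a constant. Only the $n-1$ times in $\mathcal S$ remain.

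By~\eqref{low1} and~\eqref{low2}, $C^E$ times~\eqref{maj} dominates $\Delta^{-17/10}$. Where $\kappa\ge\kappa'$ it also dominates $\Delta^{-7/5}$, because there
\begin{equation}\label{key}
C^E\Delta^{4/5}\Delta^{3/5}\ge(\kappa\kappa')^{4/5}\kappa^{3/5}\prod\la\phi_v\ra^{3/5}\ge(\kappa\kappa')^{11/10}\prod\la\phi_v\ra^{3/5}.
\end{equation}
Where $\kappa'>\kappa$, we exchange the roles of ket and bra. Set $\mathcal M=C^EE^{Cm+C\ell}T^{n-1}$. We obtain
\begin{equation}\label{ints}
\int\Delta^{-7/5}\le\mathcal M,\qquad\int_\Omega\Delta^{-17/10}\le\mathcal M\;\mathrm{Prob}(\Omega).
\end{equation}
Here $\Omega$ is any set defined by the times in $\mathcal F$, or by those in $\mathcal F'$. The probability refers to independent uniform times in $[0,T+2]$.

\step{(iv)} We next prove that
\begin{equation}\label{gain}
\int\Delta^{-2}\le C^E\mathcal M\,L^{-c(y^*+m)} .
\end{equation}
By~\eqref{ints}, a gain follows whenever $\Delta$ is large or the forest times satisfy improbable conditions. It is enough to obtain the gains from the two excesses and from the cycles of $G$ separately.

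{\it Excess.} Consider the ket, with excess $y_1$. Call a line between ket vertices {\it short} if $|\tau_l|\le L^{1/4}$. Contract the short lines, and call the resulting nodes {\it blobs}. Let $\ell_1$ be the cycle rank of the contracted graph. A spanning forest with as many short lines as possible shows that $\kappa\ge L^{\ell_1/4}$.

Let a blob involve $n_b\ge2$ particles. Counting the long lines gives $\sum_b(n_b-1)\le|\mathcal F|+\ell_1$. Each blob contains at most $n_b-1$ vertices of $\mathcal F$. So every family of blobs contains at least $\sum(n_b-1)-\ell_1$ such vertices. Let $f_1$ be the number of vertices of $\mathcal F$ within $CEL^{1/4}$ of a layer boundary. A short line between different gates lies in a blob near a boundary, and a blob is near at most two boundaries. Thus there are at most $4(f_1+\ell_1)$ such lines.

Now $\ell_0$ is the cycle rank of the graph obtained by contracting the gates. Hence $\ell_0\le\ell_1+4(f_1+\ell_1)$. Let $f_2=\sum(f_B-1)_+$, where $f_B$ counts the vertices of $\mathcal F$ in a gate. Then
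\[
y_1\le f_2+2\ell_0\le f_2+8f_1+10\ell_1 .
\]
The times in one gate lie in one layer, which has probability at most $(CL^{1/2}/T)^{f_2}$. The conditions counted by $f_1$ have probability at most $2^E(CEL^{-1/4})^{f_1}$. Whichever of $f_2,f_1,\ell_1$ is largest, we gain $L^{-cy_1}$. The bra is treated in the same way.

{\it Cycles of $G$.} We construct a sequence of $\beta\ge m/C$ cycles, with $\beta\ge1$ unless $G$ is a tree. Each cycle has two marked edges of a common color, and the marked pairs are disjoint. Each cycle also has {\it pivots}. These are either the common end of the marked edges or all the particles of the cycle. To each pivot $j$ belongs a set $A_j$ of particles that meets the cycle only in $j$. Every later cycle is contained in $A_j$ or disjoint from it.

A {\it block} will mean a maximal $2$-connected subgraph with at least three particles. For a pivot $j$ in a block of the current graph, $A_j$ is the component of $j$ after the edges of that block are removed. Suppose that some $j$ has degree three or four in a block. Two of these edges share a color, and they lie on a cycle of the block. Select this cycle with pivot $j$, and delete the edges of the block at $j$. At most eight branch points disappear. Repeat this as long as possible.

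Suppose $b$ blocks remain. Each is a cycle or contains particles of block degree at least five. Apart from those particles there are at most $4b$ branch points, as one sees from the block tree of the core. Select each block that is a cycle, with all its particles as pivots.

In each other block use an $st$-numbering~\cite{LEC}. This is an ordering of a $2$-connected graph in which all initial and final segments induce connected subgraphs. Reversing it if necessary, at least half of the particles of degree at least five have three earlier neighbors. For each such $j$, take two equally colored edges to earlier particles, and close them to a cycle through earlier particles. List these cycles by decreasing $j$. This completes the construction.

Represent each edge of a selected cycle by a vertex, using the common color for the marked edges. Let $z$ be a flow with transfers $\pm1$ along the cycle and zero initial momenta. By~\eqref{row}, $Q(\sum_{i\in A_j}{\bf 1}_i,z)$ is, up to sign, the difference of the two times at $j$. It vanishes for the later cycles.

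Suppose that half of the cycles have a pivot where this difference exceeds $L^{1/4}$. Then~\eqref{minor}, applied to a triangular matrix, gives $\Delta\ge(L^{1/4}/CE)^{\beta/2}$. Otherwise, one of the two forests contains $\beta/4$ disjoint marked pairs whose times differ by at most $EL^{1/4}$. This has probability at most $2^\beta(CEL^{1/4}/T)^{\beta/4}$. In both cases we gain $L^{-c\beta}$, which proves~\eqref{gain}.

\step{(v)} The weights~\eqref{weight} multiply to at most $C^EL^{\delta y}(\kappa\kappa')^{1/20}$. By~\eqref{fixed} and~\eqref{low1} we must therefore integrate $\Delta^{-29/20}$. Since $\frac{29}{20}=\frac{11}{12}\cdot\frac75+\frac1{12}\cdot2$, H\"older's inequality applies to~\eqref{ints} and~\eqref{gain}. The factors $E^{Cm+C(\nu_0)y}$ are absorbed by the gain. For small $\delta$, the diagrams with a given colored graph $G$ and a given $y$ contribute at most
\[
L^2\,C^nt_0^{n-1}L^{-c(y^*+m)} .
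\]
To count the graphs, suppress the particles of degree two in the core. This leaves a multigraph with $m$ nodes and at most $2n$ edges. Given that multigraph, there are at most $C^n$ ways to restore the paths and trees and to choose the colors, and $n!$ labelings. So the number of graphs is at most
\[
C^nn!\binom{m^2+2n}{2n}\le C^nn!\,e^{2m\sqrt{2n}}\le C^nn!\,L^{4\delta m}.
\]
For $\delta$ small, summation over $m$ and $y$ proves~\eqref{diag}.

\step{Remark 4.1.} The margin between $7/5$ and $3/2$ in~\eqref{key} is what makes the argument work in three dimensions. It exists because~\eqref{low2} keeps the full factor $\kappa$ together with the crossing factors.

\section{Third Estimate by Transport of a Gaussian Measure}\label{s5}

We now return to the true evolution. Let $O$ be the Weyl operator $e^{i(\eps\xi x+\eta p)}$ in the interaction picture at time $t\le T$. Let $m_O$ be the sum of the values, divided by $n!$, of the connected diagrams built from the gates $\tilde u$, with $O$ acting on any one particle. This sum is restricted to order at most $M=\lfloor\delta_1\log L\rfloor$, where $\delta_1$ is a small constant. We prove that, for suitable $\nu_0$ and $t_0$,
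\begin{equation}\label{lln}
\Tr\Big\{\Gamma_N(t)\,\Big|\frac1N\sum_ae^{i(\eps\xi x_a+\eta p_a)}-\frac{m_O}N\Big|^2\Big\}\le\frac CL .
\end{equation}
The steps are these. (i) An exponential ansatz is set up in Fock space. (ii) A change of variables makes its squared modulus nearly Gaussian. (iii) The change of variables defines a cutoff. (iv) Unitarity compares the cut-off ansatz with the true state.

\step{(i)} Let $\varphi\in L^2(\R^3)\otimes L^2(\R^3)$ be the kernel of $\gamma^{1/2}$. In the Boson Fock space over this space, take the coherent state of $\varphi$, and let the interaction act on the first factor. The particle number is Poisson with mean $L^2$. The normalized $N$-particle component purifies $\Gamma_N$.

We realize Fock space as the holomorphic functions of $w=(w_\alpha)$ in $L^2(\mu)$, where $\mu$ is the standard complex Gaussian measure. We choose $a_\alpha=\varphi_\alpha+\partial_\alpha$ and $a_\alpha^*=z_\alpha:=\bar\varphi_\alpha+w_\alpha$. In the interaction picture,
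\[
i\partial_t\Psi=H(t)\Psi,\qquad\Psi(0)=1,\qquad H(t)=\tfrac12\sum V_{\alpha\beta,\alpha'\beta'}(t)\,z_\alpha z_\beta a_{\alpha'}a_{\beta'} .
\]
A {\it cluster} is a connected side $\mathcal A$ built from the gates $\tilde u$. Define
\[
K(t,w)=\sum_{n\ge2}\frac1{n!}\sum_{\text{order}(\mathcal A)\le M}z^{\otimes n}\cdot\mathcal A\varphi^{\otimes n},\qquad
\mathcal E=i\partial_tK-e^{-K}He^K .
\]
Within these clusters $H_0\le CMP^{3/2}\le P^2$, so~\eqref{gateeq} applies.

The polynomial $e^{-K}He^K$ is the sum of all terms in which $V_{ab}(t)$ acts within one cluster or joins two. Here single particles count as clusters. By~\eqref{gateeq}, such a term cancels against $i\partial_tK$ unless one of two things happens. Either fusing the last-layer gates of $a$ and $b$ gives more than $\nu_0$ particles, or it gives order greater than $M$. Regard $V_{ab}(t)$ as a gate in the extra layer. Then $\mathcal E$ is a sum of connected sides of order at most $2M+1$, and
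\begin{equation}\label{err}
\text{each has order}\ge M,\ \text{or has excess}\ge\nu_0-3,\ \text{or contains some }r_B .
\end{equation}

From now on we replace $K(w)$ by $K(\Pi w)$, where $\Pi$ is a projection of finite rank. Every moment used below is a finite sum of contractions of square-summable tensors, and no tensor is contracted with itself. These moments converge as $\Pi\uparrow1$, uniformly in $t$. All our bounds are independent of the rank, so we take it large after fixing $L$. The variables outside the range of $\Pi$ remain independent Gaussians.

\step{(ii)} Let $\Phi=K+\bar K$, graded by the order of the clusters. Let $\mathcal P_s$ be the Ornstein--Uhlenbeck semigroup, $\mathcal P_sF(w)=\E F(e^{-s}w+\sqrt{1-e^{-2s}}\,w')$. As formal series in the order, define
\begin{equation}\label{flow}
\Phi_s=\log\mathcal P_se^{\Phi},\qquad w_s=\zeta+\frac12\int_s^\infty\nabla\Phi_u(w_u)\,du .
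\end{equation}
Gradients and Jacobians refer to real coordinates. Differentiation shows that $\Phi_s(w_s)-|w_s|^2+\log\det D_\zeta w_s$ does not depend on $s$. Hence, order by order,
\begin{equation}\label{jac}
\Phi(w_0)-|w_0|^2+|\zeta|^2+\log\det Dw_0=\Phi_\infty ,
\end{equation}
and $\Phi_\infty$ depends only on $t$. Let $Z$, $Y$ and $c_t$ be the truncations at order $M$ of $w_0$, $(Dw_0)^{-1}$ and $\Phi_\infty$. By~\eqref{jac}, the polynomials
\[
\rho_1=DZ\,Y-1,\qquad\rho_2=\partial_t\big(\Phi(Z)-|Z|^2-c_t\big)+\mathrm{tr}(Y\,\partial_tDZ)
\]
contain only terms of order greater than $M$. For a holomorphic $F$, set
\[
[F]=|F|+|aF|+|aaF|+\Big|\Big(\sum V_{\alpha\beta,\alpha'\beta'}z_\beta a_{\alpha'}a_{\beta'}F\Big)_\alpha\Big|,
\]
with $\ell^2$ norms in the free indices. Let $\mathcal Q=[e^K]/|e^K|$.

We claim that for any fixed $A$ we can choose $\nu_0$ large and $t_0$ small so that, for Gaussian $\zeta$ and Hilbert--Schmidt norms,
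\begin{align}
&\|X\|_{L^{16}}+\|\nabla X\|_{L^{16}}\le L^{-A},&&X=\partial_t\rho_1,\ \rho_2,\ \mathcal E(Z);\label{small}\\
&\|X\|_{L^{16}}+\|\nabla X\|_{L^{16}}\le L^{3},&&X=Y-1,\ \partial_tZ,\ \partial_tDZ ;\label{mod}
\end{align}
and $\|\mathcal Q(Z)\|_{L^8}\le L^6$.

To see this, expand by the rules of Taylor and Wick, with labeled particles. The series $\Phi_s$ is the sum of the connected families of clusters and conjugate clusters. Its contracted legs carry the weight $1-e^{-2s}$, and its open legs carry $\varphi$ or $e^{-s}w$. Iteration of~\eqref{flow} arranges such families in rooted trees. The same holds for $Y$, which is an ordered exponential of $-\frac12\nabla^2\Phi_s(w_s)$. A time derivative replaces one gate by the right side of~\eqref{gateeq}. Thus each $X$ is a sum of connected terms. So are the polynomials that make up $\mathcal Q(Z)$, apart from one product of two of them. All terms have order $O(M^2)$, since a cluster has $O(M)$ legs and each leg receives order at most $M$.

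Every contraction joins a leg of a cluster to a leg of a conjugate cluster. Hence $\E|X|^{16}$ is a sum of values of diagrams with at most sixteen components. Tag each particle by the way its legs were contracted: with $\varphi$, inside some $\Phi_s$, by a substitution, by a matrix product, or in the final expectation. Record also which end is the parent. There are boundedly many tags. The diagram, the tags and boundedly many marked particles determine the term. Its coefficient is at most $C^n/n!$, because every variable $s$ comes with a factor $e^{-s}$.

For small $\delta_1$ we may therefore apply~\eqref{diag} to each component. This gives~\eqref{mod} and the bound on $\mathcal Q$. A component of order at least $M$ has $n-1\ge M/4$ or $y\ge M/2$. So it gains a factor $(Ct_0)^{M/4}$ or $L^{-cM/2}$. The other two cases in~\eqref{err} gain $L^{-c(\nu_0-3)}$ and $O(L^{-\infty})$. This proves~\eqref{small}.

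The same expansion applies to $F_O=e^{-K}d\Gamma(O)e^K$. Since the variance contains only connected diagrams,
\begin{equation}\label{var}
\E|F_O(Z)-m_O|^2\le CL^2 .
\end{equation}
Here we used that, by~\eqref{jac}, $\E F_O(Z)$ agrees up to order $M$ with the formal quotient $\E(F_Oe^\Phi)/\E e^\Phi$. This quotient is the sum of the connected diagrams. The terms of higher order are at most $L^{-A}$.

\step{(iii)} Call a quantity {\it negligible} if it is $O(L^{C-cA})$, with absolute constants $C$ and $c$. Let
\[
\mathcal R(\zeta)=\int_0^T\Big\{L^A\big(|\partial_t\rho_1|^2+|\rho_2|^2\big)+L^{-A/4}\big(|Y-1|^2+|\partial_tDZ|^2\big)\Big\}dt .
\]
Set $\theta=\theta_0(\mathcal R)\,\theta_0(|\Pi\zeta|/A')$. Here $\theta_0$ is smooth, equals one on $[0,1]$ and vanishes beyond $2$, and $A'$ is taken large after all other choices. By~\eqref{small} and~\eqref{mod}, both $1-\theta$ and $\nabla\theta$ are negligible in $L^8$.

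On the support of $\theta$ we have $|\rho_1|\le(2T)^{1/2}L^{-A/2}$ for all $t$. So $DZ$ is invertible there, with inverse $Y(1+\rho_1)^{-1}$. Let
\[
\Theta=\Phi(Z)-|Z|^2+|\zeta|^2+\log\det DZ .
\]
Then $|\partial_t(\Theta-c_t)|\le|\rho_2|+2\|Y\|\,|\rho_1|\,|\partial_tDZ|$. Hence $\Theta-c_t$ is negligible, uniformly on the support of $\theta$. Define the cutoff by
\[
\chi(t,w)^2=\sum_{\zeta:\ Z(t,\zeta)=w}\theta(\zeta)^2 .
\]
We do not need $Z$ to be injective. The function $\chi$ is Lipschitz and compactly supported in $\Pi w$. By the area formula,
\[
\int F\chi^2e^{\Phi}\,d\mu=\E\big[\theta^2F(Z)e^{\Theta}\big].
\]
Differentiating the preimages and using the Cauchy--Schwarz inequality, we find
\[
|\nabla\chi|^2\le4\sum\|Y\|^2|\nabla\theta|^2,\qquad|\partial_t\chi|^2\le4\sum\|Y\|^2|\partial_tZ|^2|\nabla\theta|^2 .
\]
The area formula and H\"older's inequality now show that
\begin{equation}\label{neg}
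\big\|\big(|\partial_t\chi|+\mathcal Q|\nabla\chi|+\chi|\mathcal E|\big)e^K\big\|_{L^2(\mu)}\le e^{c_t/2}\times\text{negligible}.
\end{equation}
Moreover, $\|\chi e^K\|^2=e^{c_t}(1+\text{negligible})$.

\step{(iv)} For holomorphic $F_1,F_2$, Gaussian integration by parts gives
\[
\la F_1,\chi z_\alpha F_2\ra=\la a_\alpha F_1,\chi F_2\ra+\la F_1,(\bar\partial_\alpha\chi)F_2\ra .
\]
Apply this twice to each of $\la F_1,\chi HF_2\ra$ and $\la HF_1,\chi F_2\ra$. The terms with no derivative on $\chi$ cancel, and so
\begin{equation}\label{green}
|\la F_1,\chi HF_2\ra-\la HF_1,\chi F_2\ra|\le C\int|\nabla\chi|\,[F_1]\,[F_2]\,d\mu .
\end{equation}
First take $F_1=F_2=e^K$, with $\chi^2$ in place of $\chi$. By~\eqref{neg}, the time derivative of $\|\chi e^K\|^2$ is $e^{c_t}$ times a negligible quantity. Since $\chi e^K=\theta$ at $t=0$, it follows that $c_t$ is negligible on $[0,T]$.

Next take $F_1=\Psi$ and $F_2=e^K$. The particle number is conserved, so $\|[\Psi]\|_{L^2}\le CL^3$. By~\eqref{neg} and~\eqref{green}, the time derivative of $\la\Psi,\chi e^K\ra$ is negligible. We conclude that
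\begin{equation}\label{norm}
\sup_{t\le T}\|\Psi(t)-\chi e^K\|_{L^2(\mu)}\quad\text{is negligible.}
\end{equation}

Finally, let $F_1=(d\Gamma(O)-m_O)\Psi$. In $\|F_1\|^2=\la(d\Gamma(O)-m_O)^*F_1,\Psi\ra$, replace $\Psi$ by $\chi e^K$. Then use~\eqref{green} with $d\Gamma(O)$ in place of $H$. Up to negligible errors the result is $\la F_1,\chi(F_O-m_O)e^K\ra$. Fix $A$ large. By~\eqref{var}, $\|F_1\|^2\le CL^2$. The sector with $N$ particles has probability at least $c/L$, and it is invariant under $H$ and $d\Gamma(O)$. Restricting to it and dividing by $N^2$ proves~\eqref{lln}.

\section{Tree Diagrams and the Boltzmann Equation}\label{s6}

In view of~\eqref{lln}, it remains to show that at time $t/\eps$
\begin{equation}\label{ident}
L^{-2}m_O\longrightarrow\int e^{i(\xi x+\eta v)}f(t,x,v)\,dx\,dv .
\end{equation}
By~\eqref{diag}, the $n$-particle terms of $L^{-2}m_O$ are bounded by $Cn(Ct_0)^{n-1}$, and only tree diagrams survive the limit. We may therefore fix $n$. We first reduce the trees to a Picard series, and then compute its collision operator.

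\subsection{Reduction to collisions of finite duration}

Each edge of a tree diagram carries a ket vertex, a bra vertex, or both. There are no closing vertices, and the matrices $M_I$ of Section~\ref{s4} are triangular. Thus $\Delta\ge c\prod\la t_e-t_e'\ra^2$, where the product runs over the doubled edges. By~\eqref{fixed}, the region where some $|t_e-t_e'|>R_1$ contributes $O(R_1^{-2})$.

Outside this region, remove the times for which two edges lie in the same or adjacent layers, or some vertex lies within $L^{1/4}$ of a boundary. Their relative measure is $o(1)$. By~\eqref{symb}, all symbols then converge to $(2\pi)^{-3}{\sf t}$, uniformly and with rapid decay in $k$. This suffices, because~\eqref{fixed} without the factor $\Delta^{-3/2}$ requires only sup norms.

The same reasoning applies to trees whose edges carry the operation
\[
\mathcal C_R(s)\varrho=-i\big[V_e(s),\,U_e(s,s-R)\,\varrho\,U_e(s,s-R)^*\big].
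\]
Indeed, by Duhamel's formula this is the sum of the three kinds of edge with latest time $s$ and with vertices $V_e(s')U_e(s',s-R)$. Choose $R_1$ large, then $R$ large, and then let $\eps\to0$. The $n$-particle part of $L^{-2}m_O$ then differs by an arbitrarily small amount from
\begin{equation}\label{trees}
\frac{L^{-2}}{n!}\sum_{\text{rooted trees}}\int_{[0,t/\eps]^{n-1}}\Tr\Big\{O_{\rm root}\prod_e\mathcal C_R(s_e)\,\gamma^{\otimes n}\Big\}\,ds ,
\end{equation}
where the product is time ordered. Different edges may have different large values of $R$. We may therefore average each of them over $[0,R]$.

Suppose that the times do not decrease along some path from the root. By passing to later adjacent edges, we reach an edge that avoids the root and is later than all its neighbors. The trace then vanishes, because that edge contributes a commutator. Hence~\eqref{trees} is the term of degree $n$ in the Picard series of
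\begin{equation}\label{pic}
\partial_s\gamma=\Tr_2\,\mathcal C_R(s)(\gamma\otimes\gamma),
\end{equation}
tested against $L^{-2}O$.

\subsection{The collision operator}

Return to the Schr\"odinger picture, and write one-particle operators as $(2\pi)^3\eps\int F(\xi,p)e^{i\eps\xi x}d\xi$ with $F\in L^1(d\xi\,dp)$. For fixed $R$, the Dyson series of $\mathcal C_R$ converges absolutely. In each term, the partial trace fixes one momentum transfer. What remains is an integral of shifts and phases against integrable factors $\hat V$. Thus the right side of~\eqref{pic} is $\eps$ times a bilinear map on $L^1$ that is uniformly bounded and strongly continuous at $\eps=0$.

In macroscopic time, the free flow converges strongly to free transport, and $F_\eps$ converges to the Fourier transform of $f_0$. At $\eps=0$ the collision map is local in $x$. It acts on the velocities as it does for translation-invariant states.

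To compute it, let $u_R(q',q)$ be the momentum kernel of $e^{-iR\Delta}e^{-iRh}-1$. The diagonal of the commutator in $\mathcal C_R$ is the $R$-derivative of the diagonal of $e^{-iRh}\varrho\,e^{iRh}$. By unitarity, its average over $[0,R]$ is the gain-minus-loss operator with jump rates
\[
B_R(q,dq')=(2\pi)^3R^{-1}|u_R(q',q)|^2\,dq' .
\]
The total rate is $2(2\pi)^3R^{-1}|\mathrm{Re}\,u_R(q,q)|$. By~\eqref{symb} it is bounded uniformly in $q$ and $R$, and
\[
u_R(q',q)=-i(2\pi)^{-3}\,{\sf t}(q',q)\int_0^Re^{is(q'^2-q^2)}ds+\text{remainder}.
\]
The source of the remainder at time $s$ is supported in the support of $V$. It has $L^2$ norm $O(\la s\ra^{-1/2})$. By the dual form of Kato's estimate, the remainder has squared $L^2(dq')$ norm $O(\log R)$. Therefore
\[
B_R(q,dq')\longrightarrow(2\pi)^{-2}|{\sf t}(q',q)|^2\,\delta(q'^2-q^2)\,dq'=2|q|\,\Big|\frac{{\sf t}(|q|\omega,q)}{4\pi}\Big|^2d\omega
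\]
against bounded continuous functions, locally uniformly in $q$. This is the kernel in~\eqref{Boltz}.

A tested Picard term is the integral of a bounded continuous function of the velocities against $n-1$ such kernels, with initial velocities in a compact set. It therefore converges, as $R\to\infty$, to the corresponding term for~\eqref{Boltz}. This proves~\eqref{ident}, and with~\eqref{lln} it proves~\eqref{main}.

Three questions lie outside this proof. The first is the extension to the whole lifespan of the Boltzmann solution, as in the classical case~\cite{DHM}. The second concerns initial states with Bose or Fermi symmetry, for which exchange terms alter the cross section. The third concerns potentials that are not monotone. Monotonicity was used only in step (ii) of Section~\ref{s2}, so the result extends to any nonnegative radial $V\in C_c^\infty$ for which~\eqref{res} holds.

\begin{thebibliography}{99}
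\bibitem{AR} A. Abdesselam and V. Rivasseau, Trees, forests and jungles: a botanical garden for cluster expansions, in {\it Constructive Physics}, Lecture Notes in Phys. 446 (1995).
\bibitem{BG} M. Beceanu and M. Goldberg, Schr\"odinger dispersive estimates for a scaling-critical class of potentials, Comm. Math. Phys. 314 (2012).
\bibitem{BCEP} D. Benedetto, F. Castella, R. Esposito and M. Pulvirenti, Some considerations on the derivation of the nonlinear quantum Boltzmann equation II: the low density regime, J. Stat. Phys. 124 (2006).
\bibitem{BCEPr} D. Benedetto, F. Castella, R. Esposito and M. Pulvirenti, A short review on the derivation of the nonlinear quantum Boltzmann equations, Commun. Math. Sci. 5, suppl. 1 (2007).
\bibitem{CH} X. Chen and J. Holmer, The derivation of the Boltzmann equation from quantum many-body dynamics, arXiv:2312.08239.
\bibitem{DH} Y. Deng and Z. Hani, Full derivation of the wave kinetic equation, Invent. Math. 233 (2023).
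\bibitem{DHM} Y. Deng, Z. Hani and X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.
\bibitem{DJW} Y. Deng, N. Jiang and Y. Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.
\bibitem{EE} D. Eng and L. Erd\H os, The linear Boltzmann equation as the low density limit of a random Schr\"odinger equation, Rev. Math. Phys. 17 (2005).
\bibitem{ESY} L. Erd\H os, M. Salmhofer and H.-T. Yau, On the quantum Boltzmann equation, J. Stat. Phys. 116 (2004).
\bibitem{EY} L. Erd\H os and H.-T. Yau, Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation, Comm. Pure Appl. Math. 53 (2000).
\bibitem{GM} M. G. Grillakis and D. Margetis, Apriori estimates for many-body Hamiltonian evolution of interacting Boson system, arXiv:0803.2322.
\bibitem{IO} R. J. Iorio and M. O'Carroll, Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials, Comm. Math. Phys. 27 (1972).
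\bibitem{KM} Y.-H. Kim and E. Milman, A generalization of Caffarelli's contraction theorem via (reverse) heat flow, Math. Ann. 354 (2012).
\bibitem{Lan} O. E. Lanford, Time evolution of large classical systems, Lecture Notes in Phys. 38 (1975).
\bibitem{Lav} R. Lavine, Commutators and scattering theory I: repulsive interactions, Comm. Math. Phys. 20 (1971).
\bibitem{LEC} A. Lempel, S. Even and I. Cederbaum, An algorithm for planarity testing of graphs, in {\it Theory of Graphs} (Rome, 1966), Gordon and Breach, 1967.
\bibitem{LS} J. Lukkarinen and H. Spohn, Weakly nonlinear Schr\"odinger equation with random initial data, Invent. Math. 183 (2011).
\bibitem{MNST} P. S. Madsen, P. T. Nam, H. Spohn and M.-B. Tran, On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas, arXiv:2605.13499.
\bibitem{Nic} H. Nicolai, On a new characterization of scalar supersymmetric theories, Phys. Lett. B 89 (1980).
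\bibitem{Sp} H. Spohn, Kinetic equations for quantum many-particle systems, arXiv:0706.0807.
\bibitem{Wu} T. T. Wu, Some nonequilibrium properties of a Bose system of hard spheres at extremely low temperatures, J. Math. Phys. 2 (1961).
\end{thebibliography}

\end{document}
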